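\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathrsfs,enumerate}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\bE}{\mathbf E}
\newcommand{\mP}{\mathbb P}
\newcommand{\mQ}{\mathbb Q}
\newcommand{\mG}{\mathbb G}
\newcommand{\bC}{\mathbf C}
\newcommand{\bd}{\mathbf d}
\newcommand{\fg}{\mathfrak g}
\newcommand{\dif}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\e}{\mathrm e}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\nn}[1]{[\![#1]\!]}
\allowdisplaybreaks

\begin{document}

\title{Singular kinetic equations in the whole subcritical regime}
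\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the kinetic Kolmogorov equation on $\R^{2d}$, and the associated second order SDE, when the drift is a stationary Gaussian distribution of anisotropic regularity $-\alpha$ whose law is even in the velocity. Every $\alpha<1$ is allowed, there is no condition on the divergence, and no renormalization is needed. Hao, Zhang, Zhu and Zhu reached $\alpha<2/3$. Counterexamples show that the threshold $1$ is sharp and that the symmetry cannot be dropped. The proof treats the Dyson series as a rough path with values in heat kernels and bounds its Feynman diagrams at all orders. As applications we obtain uniqueness for the McKean--Vlasov equation with a distributional interaction kernel, and propagation of chaos in the singular environment for bounded kernels.
\end{abstract}

\subjclass[2020]{60H17, 60H10, 35Q84}
\maketitle
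\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The subject of this paper is the kinetic equation on $\R^{2d}$
\begin{equation}\label{PDE}
\partial_tu=\Delta_vu+v\cdot\nabla_xu+W\cdot\nabla_vu+f,\qquad u(0)=u_0,
\end{equation}
together with the SDE
\begin{equation}\label{SDE}
\dif X_t=V_t\,\dif t,\qquad \dif V_t=W(X_t,V_t)\,\dif t+\sqrt2\,\dif B_t .
\end{equation}
The force $W$ is a typical realization of a stationary Gaussian random distribution. Its regularity $-\alpha$ is measured in the scale where one derivative in $x$ counts as three in $v$. Zooming in replaces $W$ by $\lambda W(\lambda^3x,\lambda v)$, which is of size $\lambda^{1-\alpha}$. The subcritical regime is therefore $\alpha<1$.

The product $W\cdot\nabla_vu$ is classically defined only for $\alpha<1/2$. Hao, Zhang, Zhu and Zhu \cite{HZZZ} built a kinetic paracontrolled calculus and reached $\alpha<2/3$. Chen, Hao and Zhang \cite{CHZ} then covered $\alpha<1$ for drifts whose divergence in $v$ is bounded or, for the PDE, no rougher than the drift. A Gaussian field with independent components is in general not of this kind.

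Two obstacles appear beyond $2/3$. The number of ill-defined products tends to infinity as $\alpha\uparrow1$. Moreover, the operator $\Delta_v+v\cdot\nabla_x$ is invariant under Galilean boosts, whereas the law of $W$ is not. So the expectations of these products are functions of $v$, and they do not vanish by symmetry. It was shown in \cite{HZZZ} that the first of them converges nevertheless. We prove that there is no divergence at any order.

A second motivation, also from \cite{HZZZ}, is the system of $M$ particles in the environment $W$,
\begin{equation}\label{IPS}
\dif X^i_t=V^i_t\dif t,\qquad \dif V^i_t=\Big(W(X^i_t,V^i_t)+\frac1M\sum_{j\ne i}K(X^i_t-X^j_t)\Big)\dif t+\sqrt2\,\dif B^i_t .
\end{equation}
Its formal limit is
\begin{equation}\label{MV}
\dif X_t=V_t\dif t,\qquad \dif V_t=\big(W(X_t,V_t)+K*\rho_t(X_t)\big)\dif t+\sqrt2\,\dif B_t,\qquad\rho_t=\mathrm{Law}(X_t).
\end{equation}
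Here laws are taken with $W$ frozen. The density of $(X_t,V_t)$ formally solves
\begin{equation}\label{FP}
\partial_tu=\Delta_vu-v\cdot\nabla_xu-\mathrm{div}_v\big((W+K*\rho_t)u\big),\qquad \rho_t=\int u(t,\cdot,v)\,\dif v .
\end{equation}

\subsection{Main results}
Write $z=(x,v)$, $\zeta=(\xi,\eta)$ and $|z|_a=|x|^{1/3}+|v|$. Let $W$ be a centered stationary $\R^d$-valued Gaussian distribution on $\R^{2d}$, defined on $(\Omega,\mathbf P)$, with
\[
\bE[W_i(z)W_j(z')]=\int\e^{\ii\zeta\cdot(z-z')}Q_{ij}(\zeta)\,\mu(\dif\zeta).
\]
We take $\mu$ to be the trace of the spectral measure, so that $|Q_{ij}|\le1$. Our two assumptions are
\begin{gather}
\text{$\mu$ and $Q$ are invariant under }(\xi,\eta)\mapsto(\xi,-\eta),\tag{S}\label{S}\\
\mu\{\zeta:|\zeta-\zeta'|_a\le R\}\le c_\mu R^{2\beta}\quad\text{for all }\zeta'\in\R^{2d},\ R\ge1.\tag{A$_\beta$}\label{A}
\end{gather}
The first says that $W(x,-v)$ has the same law as $W(x,v)$. The second gives $W$ local regularity $-\alpha$ for every $\alpha>\beta$. In \cite[Theorem 7.2]{HZZZ} the components are i.i.d., \eqref{S} holds, and
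\begin{equation}\label{HA}
\sup_{\zeta'}\int(1+|\zeta+\zeta'|_a)^{-2\beta}\mu(\dif\zeta)<\infty
\end{equation}
for some $\beta<2/3$. Condition \eqref{HA} implies \eqref{A}.

Let $\varphi$ be a smooth compactly supported probability density which is even in $v$. Put $\varphi_m=m^{2d}\varphi(m\,\cdot)$ and $W_m=W*\varphi_m$ for $m\in\mathbb N$. The remaining notation is explained in Subsection \ref{sec:not}.

\begin{theorem}\label{main}
Assume \eqref{S} and \eqref{A} with $0\le\beta<1$. Let $T>0$, $\alpha\in(\beta\vee\frac12,1)$ and $\kappa\in(0,\frac12]$. For almost every realization of $W$ the following statements hold, with finite random constants $C$.
\begin{enumerate}[\rm(i)]
\item The transition densities of \eqref{SDE} with drift $W_m$ converge, locally uniformly on $(0,T]\times\R^{2d}\times\R^{2d}$, to a transition density $p$, and
\[
p_t(z,z')+\sqrt t\,|\nabla_vp_t(z,z')|\le Ct^{-2d}\exp\big(Ct^2\br z^{2\kappa}-|z'-\Gamma_tz|_t^2/C\big).
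\]
\item Let $q\ge0$, $u_0\in\bC^1_q$ and $f\in L^\infty_TL^\infty_q$. Then \eqref{PDE} has a unique solution $u$ in the sense of Definition \ref{def:sol}, and
\[
\sup_{t\le T}\|u(t)-P_tu_0\|_{\bC^{2-\alpha}_{q+\kappa}}\le C\big(\|u_0\|_{\bC^1_q}+\|f\|_{L^\infty_TL^\infty_q}\big).
\]
The solutions $u_m$ with drift $W_m$ satisfy $\sup_{t\le T}\|u_m(t)-u(t)\|_{\bC^{2-\alpha}_{q+\kappa}}\to0$.
\item For every initial law, the martingale problem for \eqref{SDE} (Definition \ref{def:mp}) has a unique solution. It is the weak limit of the laws with drift $W_m$. It is also the law of a process $Z=(X,V)$ with $\dot X=V$ such that, for a Brownian motion $B$ in the filtration of $(Z,B)$,
\begin{equation}\label{weak}
V_t=V_0+\lim_{m\to\infty}\int_0^tW_m(Z_s)\,\dif s+\sqrt2B_t\quad\text{in probability, uniformly in }t\le T .
\end{equation}
\end{enumerate}
Two choices of $\varphi$ give almost surely the same limits.
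\end{theorem}

For example, take $d=1$ and $\mu=|\xi|^{-r}\dif\xi\,\dif\eta$ with $r<1$. This field is white in $v$, and $2\beta=4-3r$. The admissible range grows from $r>8/9$ to $r>2/3$. For $d=2$, every field $W(v)$ with i.i.d.\ components and spectral density $(1+|\eta|)^{-\varepsilon}$, $\varepsilon>0$, is covered. Singular Gaussian sources $f$ are treated in Remark \ref{rem:source}.

For the mean field problem, let $K_m$ be the convolution of $K$ with a standard mollifier at scale $1/m$, and let $H$ denote relative entropy.

\begin{theorem}\label{mainMV}
Under the assumptions of Theorem \ref{main}, the following holds almost surely. Let $K\in\bC^{-\gamma_1/3}(\R^d)$ with $0<\gamma_1<1-\alpha$, and let $\nu$ be a probability measure on $\R^{2d}$ with a finite moment of some positive order.
\begin{enumerate}[\rm(i)]
\item The martingale problem for \eqref{MV} with initial law $\nu$ has a unique solution $\mQ$. It is the weak limit of the solutions with coefficients $(W_m,K_m)$. Their densities, which solve \eqref{FP} with these coefficients, converge in $L^1$ at each time $t\in(0,T]$.
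\item If $K$ is bounded and measurable, the martingale problem for \eqref{IPS} with initial law $\nu^{\otimes M}$ has a unique solution. The law $\mP^{M,k}$ of its first $k$ paths satisfies $H(\mP^{M,k}\,|\,\mQ^{\otimes k})\le Ck/M$, where $C$ depends only on $d,T,\|K\|_\infty$.
\end{enumerate}
\end{theorem}

In \cite[Theorems 1.2 and 1.3]{HZZZ} uniqueness requires a bounded $K$, and \eqref{FP} is solved only when $\mathrm{div}_vW=0$. Propagation of chaos is left open there.

Our last result shows that neither hypothesis of Theorem \ref{main} can be removed.

\begin{theorem}\label{sharp}
\begin{enumerate}[\rm(i)]
\item For $d=3$ there is a field satisfying \eqref{S} and \eqref{A} with $\beta=1$ such that the laws of \eqref{SDE} with drifts $W_m$, started at $0$, are almost surely not tight.
\item For $d=4$ there is a field satisfying \eqref{S} and \eqref{HA} with $\beta=1$ such that, for $u_0=v_1$ and $f=0$,
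\begin{equation}\label{blow}
\sup_{t\le1,\,|z|\le1}\big(|u_m|+|\nabla_vu_m|\big)\to\infty\quad\text{in probability}.
\end{equation}
\item For $d=2$ there is a field satisfying \eqref{A} with $\beta=1/2$, but not \eqref{S}, for which \eqref{blow} holds.
\end{enumerate}
\end{theorem}

\begin{remark}
The fields in Theorem \ref{sharp} do not have i.i.d.\ components, and we do not decide the endpoint within that smaller class. Our deterministic results (Sections \ref{sec:hk}--\ref{sec:mv}) hold for every $\alpha<1$, but they use a different enhancement of the drift than the renormalized pairs of \cite{HZZZ}. We construct it for Gaussian fields and do not claim that every renormalized pair has one.
\end{remark}

\subsection{Sketch of proofs and structure of the paper}
In Section \ref{sec:pre} we expand the transition kernel in powers of the drift. The terms $S_n(s,t)$ satisfy Chen's relation, and an enhanced drift is a Cauchy sequence for finitely many of them. Section \ref{sec:hk} shows that these control the whole series. This is an adaptation of Lyons' extension theorem \cite{Ly} to heat kernels; for related uses of rough paths with operators see \cite{GT,BG}. Section \ref{sec:lin} solves the linear problems, with a notion of solution modelled on that of Davie \cite{Da}. Section \ref{sec:mv} treats the mean field problem.

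The core of the paper is Section \ref{sec:prob}, where we bound the second moment of $S_n$ for every $n$. We order the time intervals of each Feynman diagram by length, following Hepp \cite{He}; see also \cite{Ha18}. The only divergent subdiagrams are runs of consecutive vertices paired among themselves. Reflecting the velocity frequencies inside such a run would cancel the divergence if there were no transport. The error is proportional to the shift that transport produces in the frequency. A large shift, however, is compatible with the frequencies on both sides of the run only if one time variable lies in a short interval. These two effects balance exactly, also for nested runs. Section \ref{sec:sharp} contains the counterexamples.

\subsection{Further relevant literature}
Nondegenerate diffusions with drift of regularity above $-2/3$ were constructed in \cite{DD,CC}, and the formulation \eqref{weak} goes back to \cite{BC}. For $\alpha<1/2$, heat kernel bounds are proved in \cite{PZ} and, in the kinetic case, in \cite{MP}. Our kernel norms measure the same increments as the estimates in \cite{MP}. Kinetic McKean--Vlasov equations in that range are studied in \cite{IPRT}. For divergence free drifts one can go beyond the critical scaling: see \cite{HZ,GP} for nondegenerate equations and \cite{CR} for kinetic equations with function-valued drifts.

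If $W$ depends only on $v$, the problem is essentially parabolic and is of the type addressed by regularity structures \cite{Ha14,CH}. The stationarity on which those stochastic estimates rest fails once $W$ depends on $x$. The entropy argument for Theorem \ref{mainMV}(ii) is the one of \cite{JW}, used on path space as in \cite{La}. The rate $k/M$ is obtained in \cite{HZZ} for drifts and kernels that are functions in a kinetic Kato class.

\subsection{Notations and conventions}\label{sec:not}
Result numbers in \cite{HZZZ} refer to its 2021 arXiv version. We put
\[
\br z=(1+|z|^2)^{1/2},\qquad\Gamma_tz=(x+tv,v),\qquad|z|_t^2=t^{-3}|x|^2+t^{-1}|v|^2,\qquad\delta_yf=f(\cdot+y)-f .
\]
The semigroup of $\Delta_v+v\cdot\nabla_x$ is $P_t$. For $q\ge0$ and $\gamma\in(0,1)$ we use the norms
\begin{gather*}
\|f\|_{L^\infty_q}=\sup_z\br z^{-q}|f(z)|,\qquad
\|f\|_{\bC^1_q}=\|f\|_{L^\infty_q}+\sup_{|y|_a\le1}\frac{\|\delta_yf\|_{L^\infty_q}}{|y|_a},\\
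\|f\|_{\bC^{1+\gamma}_q}=\|f\|_{L^\infty_q}+\|\nabla_vf\|_{L^\infty_q}+\sup_{|y|_a\le1}\frac{\|\delta_y\nabla_vf\|_{L^\infty_q}}{|y|_a^\gamma}+\sup_{|x|\le1}\frac{\|\delta_{(x,0)}f\|_{L^\infty_q}}{|x|^{(1+\gamma)/3}} .
\end{gather*}
For $s<0$, $\bC^s_a$ is the unweighted anisotropic space with norm $\sup_j2^{js}\|\mathcal R_jf\|_\infty$, where $\mathcal R_j$ are the Littlewood--Paley blocks for $|\cdot|_a$. The isotropic analogue is $\bC^s(\R^d)$. A kernel $k(z,z')$ is identified with its integral operator, and $k_1k_2$ means composition. Derivatives $\nabla_v$ of a kernel act on $z$. Positive constants $C,c$ may change between lines, and $A\lesssim B$ means $A\le CB$.

\section{Preliminaries}\label{sec:pre}

Fix $T>0$, $\alpha\in(\frac12,1)$ and $\kappa\in(0,\frac12]$, and set
\[
\gamma=1-\alpha,\qquad\sigma=\gamma/2,\qquad N=\lceil3/\sigma\rceil .
\]
For $0\le s<t\le T$ we always write $\tau=t-s$ and $\vartheta=\tau\br z^\kappa$.

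\subsection{Norms on kernels}
Let $g^\Lambda_\tau$ be the heat kernel of $\Lambda\Delta_v+v\cdot\nabla_x$. It equals $c(\Lambda\tau^2)^{-d}\exp(-\mathcal Q_\tau(z'-\Gamma_\tau z)/\Lambda)$, where $\mathcal Q_\tau$ is a quadratic form comparable with $|\cdot|_\tau^2$. Hence, for $\Lambda'>\Lambda$, $C_0,q\ge0$ and $|y|_a,|y'|_a\le\sqrt\tau$,
\begin{equation}\label{G}
\e^{C_0|z'-\Gamma_\tau z|_\tau}\br{z'}^qg^\Lambda_\tau(z+y,z'+y')\lesssim\br z^qg^{\Lambda'}_\tau(z,z').
\end{equation}
Consider the two families of operators
\[
\mathfrak D=\big\{1,\ \nabla_v,\ |y|_a^{-\gamma}\delta_y\nabla_v,\ |x|^{-(1+\gamma)/3}\delta_{(x,0)}\big\},\qquad
\mathfrak D'=\big\{1,\ |y|_a^{-\gamma}\delta_y\big\},
\]
where $y$ and $x$ range over all nonzero vectors. Their orders $|D|$ are $0,1,1+\gamma,1+\gamma$ and $0,\gamma$, respectively. If $D$ contains the increment $\delta_y$, put $D^+G=G+G(\cdot+y)$; otherwise put $D^+G=G$. For a positive kernel $G$, let $\|k\|_{\tau,G}$ be the least $A$ such that
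\[
|D_zD'_{z'}k|\le A\,\tau^{-(|D|+|D'|)/2}\,D_z^+D'^+_{z'}G\qquad\text{for all }D\in\mathfrak D,\ D'\in\mathfrak D'.
\]
By the triangle inequality it suffices to test increments with $|y|_a\le\sqrt\tau$. The explicit formula gives $\|P_\tau\|_{\tau,g_\tau^\Lambda}\lesssim1$ for $\Lambda\ge2$. In a composition, $D$ acts on the first factor and $D'$ on the last. Since $|D|+|D'|\le2$, for $\tau=\tau_1+\dots+\tau_r$ we get
\begin{equation}\label{prod}
\|k_1\cdots k_r\|_{\tau,G_1\cdots G_r}\le\frac{\tau}{\tau_1\wedge\tau_r}\prod_{i=1}^r\|k_i\|_{\tau_i,G_i}.
\end{equation}

\subsection{Enhanced drifts}
We call a measurable $b:[0,T]\times\R^{2d}\to\R^d$ \emph{regular} if it is smooth in $z$, if $|b|\lesssim\br z^{1/2}$, and if all its $z$-derivatives grow at most polynomially, uniformly in time. Then \eqref{SDE} with drift $b$ has a unique global solution, with transition operators $P^b_{s,t}$. The \emph{Dyson terms} of $b$ are
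\[
S^b_0(s,t)=P_\tau,\qquad S^b_n(s,t)=\int_s^tP_{r-s}\,b_r\cdot\nabla_vS^b_{n-1}(r,t)\,\dif r .
\]
They have smooth kernels, because in the $n$-fold integral one factor $P$ always has time at least $\tau/(n+1)$. Splitting the domain of integration gives Chen's relation
\begin{equation}\label{chen}
S^b_n(s,t)=\sum_{k=0}^nS^b_k(s,r)S^b_{n-k}(r,t),\qquad s<r<t .
\end{equation}

\begin{lemma}\label{lem:dyson}
If $b$ is regular and $f$ is bounded, then $P^b_{s,t}f=\sum_nS^b_n(s,t)f$ pointwise, and $|S^b_n(s,t)f(z)|\le C_{n,b}(\tau\br z)^{n/2}\|f\|_\infty$.
\end{lemma}
\begin{proof}
Let $Y$ solve \eqref{SDE} with zero drift and $Y_s=z$. Let $\mathcal M=2^{-1/2}\int_s^\cdot b_r(Y_r)\cdot\dif B_r$, with iterated It\^o integrals $I_n$. Since $[\mathcal M]_t\lesssim\tau\sup\br Y$ has all exponential moments, Girsanov's theorem gives $P^b_{s,t}f(z)=\E[f(Y_t)\sum_nI_n(t)]$. The Hermite expansion shows that $\sum_n|I_n|\le\exp(|\mathcal M|+[\mathcal M]/2)$, which is integrable. From $f(Y_t)=P_\tau f(z)+\sqrt2\int_s^t\nabla_vP_{t-r}f(Y_r)\cdot\dif B_r$ and induction, $\E[f(Y_t)I_n(t)]=S^b_n(s,t)f(z)$. Finally, $\|I_n(t)\|_{L^2}\lesssim(\tau\br z)^{n/2}$ by the Burkholder--Davis--Gundy inequality.
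\end{proof}

\begin{definition}\label{def:enh}
For regular $b,b'$ and $\Lambda\ge2$ put
\[
\bd_\Lambda(b,b')=\max_{1\le n\le N}\ \sup_{s<t}\big\|S^b_n(s,t)-S^{b'}_n(s,t)\big\|_{\tau,\vartheta^{n\sigma}g^\Lambda_\tau},\qquad\nn b_\Lambda=\bd_\Lambda(b,0).
\]
An \emph{enhanced drift} is an element of the completion of $\{b\text{ regular}:\nn b_\Lambda<\infty\}$ under $\bd_\Lambda$, for some $\Lambda$.
\end{definition}

The kernels $S^b_n$, $n\le N$, extend by continuity to enhanced drifts. Since $\bd_{\Lambda'}\lesssim\bd_\Lambda$ for $\Lambda'>\Lambda$, we may always increase $\Lambda$, and we usually omit it.

\section{Kinetic heat kernel estimates}\label{sec:hk}

In this section $b,b'$ are enhanced drifts with $\nn b,\nn{b'}\le A$. Constants depend on them only through $A$ and $\Lambda$.

\subsection{The extension theorem}
\begin{theorem}\label{ext}
The map $b\mapsto P^b$ extends from regular to enhanced drifts, and $P^b$ is a Markov transition density. With $\bar g_\tau=\e^{C\vartheta^2}g^{2\Lambda}_\tau$ and $0\le r\le N+1$,
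\begin{align}
\Big\|P^b_{s,t}-\sum_{n<r}S^b_n(s,t)\Big\|_{\tau,\vartheta^{r\sigma}\bar g_\tau}&\lesssim1,\label{K1}\\
\big\|P^b_{s,t}-P^{b'}_{s,t}\big\|_{\tau,\vartheta^\sigma\bar g_\tau}&\lesssim\bd(b,b').\label{K2}
\end{align}
\end{theorem}
\begin{proof}
It suffices to prove the estimates for regular drifts. The extension then exists by \eqref{K2}. Positivity, unit mass and the Chapman--Kolmogorov identity pass to the limit by dominated convergence, since $2\kappa\le1$.

Let $Y$ be the Gaussian process with transition density $g^\Lambda$, and define
\[
\mathcal W=\sup_{u\le\tau}\br{Y_u}^\kappa,\qquad G^n_\tau(z,z')=g^\Lambda_\tau(z,z')\,\E\big[\mathcal W^{n\sigma}\,\big|\,Y_0=z,\ Y_\tau=z'\big].
\]
The Markov property gives $G^k_{\tau_1}G^l_{\tau_2}\le G^{k+l}_{\tau_1+\tau_2}$. Put $a_n=\sup_{s<t}\tau^{-n\sigma}\|S^b_n(s,t)\|_{\tau,G^n_\tau}$. Then $a_0\lesssim1$, and $a_n\le A$ for $1\le n\le N$.

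Let $n>N$, and let $\mathcal D_j$ be the partition of $[s,t]$ into $2^j$ equal intervals. By Lemma \ref{lem:dyson}, the operators $\sum_{[u,u']\in\mathcal D_j}P_{u-s}S^b_n(u,u')P_{t-u'}$ tend to zero pointwise on bounded functions as $j\to\infty$. Telescoping with \eqref{chen} therefore gives
\begin{equation}\label{dyad}
S^b_n(s,t)=\sum_{j\ge0}\sum_{[u,u']\in\mathcal D_j}\sum_{k=1}^{n-1}P_{u-s}\,S^b_k(u,\bar u)\,S^b_{n-k}(\bar u,u')\,P_{t-u'},\qquad\bar u=\frac{u+u'}2 .
\end{equation}
Apart from factors $P_0$, each factor has time at least $2^{-j-1}\tau$. By \eqref{prod} and $n\sigma\ge3$,
\[
a_n\le C\sum_{j\ge0}4^j2^{-(j+1)n\sigma}\sum_{k=1}^{n-1}a_ka_{n-k}\le C_1\,2^{-n\sigma}\sum_{k=1}^{n-1}a_ka_{n-k},
\]
where $C_1$ does not depend on $n$. In particular, every $a_n$ is bounded in terms of $A$. Choose $n_1>N$ with $2C_1n2^{-n\sigma/2}\le1$ for $n\ge n_1$. Then choose $A_1$ so that
\begin{equation}\label{fact}
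a_n\le A_1^n(n!)^{-\sigma/2}
\end{equation}
for $1\le n<n_1$. Since $\binom nk\le2^n$, induction gives \eqref{fact} for all $n\ge1$. Subtracting \eqref{dyad} for $b$ and $b'$ gives, for the analogous norms $a_n'$ of $S^b_n-S^{b'}_n$, the same recursion with $a_k'$ in place of one factor and $2C_1$ in place of $C_1$. After increasing $A_1$ we obtain $a'_n\le\bd(b,b')A_1^n(n!)^{-\sigma/2}$.

It remains to sum over $n$. For $\lambda\ge0$ we have $\sum_{n\ge r}A_1^n\lambda^{n\sigma}(n!)^{-\sigma/2}\lesssim\lambda^{r\sigma}\e^{C\lambda^2}$, and we take $\lambda=\tau\mathcal W$. By Gaussian conditioning and scaling, the bridge satisfies $\sup|Y|\lesssim|z|+\varpi$. Here $\varpi=1+|z'-\Gamma_\tau z|_\tau+\Theta$, and $\Theta\ge0$ has a Gaussian tail that does not depend on $\tau,z,z'$. Thus $\lambda\lesssim\vartheta\varpi$ and $\lambda^2\lesssim\vartheta^2+\varpi$. Taking expectations and using \eqref{G} proves \eqref{K1} and \eqref{K2}.
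\end{proof}

\subsection{Estimates with polynomial weights}
\begin{lemma}\label{poly}
For every $q\ge0$,
\begin{align}
\|P^b_{s,t}f\|_{L^\infty_q}&\lesssim\|f\|_{L^\infty_q},\label{P1}\\
\|P^b_{s,t}f-P^{b'}_{s,t}f\|_{L^\infty_{q+\kappa}}&\lesssim\tau^\sigma\bd(b,b')\|f\|_{L^\infty_q},\label{P2}\\
\|P^b_{s,t}f\|_{\bC^{1+\gamma}_{q+\kappa}}&\lesssim\tau^{-(1+\gamma)/2}\|f\|_{L^\infty_q},\label{P3}\\
\|P^b_{s,t}f-P_\tau f\|_{\bC^{1+\gamma}_{q+\kappa}}&\lesssim\|f\|_{\bC^1_q}.\label{P4}
\end{align}
\end{lemma}
\begin{proof}
We may assume that the drifts are regular and that $f$ has norm one. Let $Z$ be the diffusion with drift $b$ and $Z_s=z$. If $h\le\br z^{-\kappa}$, then \eqref{K1} gives
\begin{equation}\label{incr}
\E|Z_{s+h}-\Gamma_hz|^r\lesssim h^{r/2}\qquad\text{for every }r\ge0 .
\end{equation}
For $q\ge1$ it follows that $\E\br{Z_{s+h}}^q\le\br z^q(1+Ch+C\sqrt h/\br z)$. The last factor is always at most a constant $C_2$. If $h=\br z^{-\kappa}$, it is at most $\e^{C_3h}$.

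Define $t_0=s$ and $t_{k+1}=(t_k+\br{Z_{t_k}}^{-\kappa})\wedge t$. These times reach $t$ after finitely many steps. Let $c_k=1$ if $t_k<t$, and $c_k=1/C_2$ otherwise. Then $c_k\e^{-C_3t_k}\br{Z_{t_k}}^q$ is a supermartingale. Its maximal inequality, used with a larger exponent, yields
\begin{equation}\label{max}
\E\max_k\br{Z_{t_k}}^q\lesssim\br z^q\qquad\text{for every }q\ge0 .
\end{equation}
This implies \eqref{P1}. The strong Markov property gives
\[
(P^b_{s,t}f-P^{b'}_{s,t}f)(z)=\E\sum_k\big[(P^b_{t_k,t_{k+1}}-P^{b'}_{t_k,t_{k+1}})P^{b'}_{t_{k+1},t}f\big](Z_{t_k}).
\]
Put $\vartheta_k=(t_{k+1}-t_k)\br{Z_{t_k}}^\kappa\le1$. By \eqref{K2} and \eqref{P1}, the $k$th term is at most $C\bd(b,b')\vartheta_k^\sigma\br{Z_{t_k}}^q$. All steps but the last have $\vartheta_k=1$, so $\sum_k\vartheta_k^\sigma\lesssim\tau^\sigma\max_k\br{Z_{t_k}}^\kappa$. Now \eqref{P2} follows from \eqref{max}.

Next let $D\in\mathfrak D$ have an increment with $|y|_a\le1$, or none, and let $h=\tau\wedge\br z^{-\kappa}$. Writing $P^b_{s,t}=P^b_{s,s+h}P^b_{s+h,t}$, we get $|DP^b_{s,t}f(z)|\lesssim h^{-|D|/2}\br z^q$ from \eqref{K1} and \eqref{P1}. This proves \eqref{P3}. Applied to the drifts $b$ and $0$, it also proves \eqref{P4} at points where $\vartheta\ge1$. If $\vartheta\lesssim1$ and $|y|_a\le\sqrt\tau$, we subtract the constant $f(\Gamma_\tau z)$ from $f$, which does not change $(P^b_{s,t}-P_\tau)f$. Then \eqref{K1} with $r=1$ gives
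\[
|D(P^b_{s,t}-P_\tau)f(z)|\lesssim\vartheta^\sigma\tau^{(1-|D|)/2}\br z^q\le\tau^{(1+\gamma-|D|)/2}\br z^{q+\kappa}.
\]
Increments with $|y|_a>\sqrt\tau$ are handled by the cases $D=1$ and $D=\nabla_v$ at $z$ and $z+y$.
\end{proof}

\subsection{Adding a less singular drift}
\begin{lemma}\label{pert}
Let $0<\gamma_1<\gamma$, and let $h,h'$ have norm at most $A$ in $L^\infty_T\bC_a^{-\gamma_1}$. If $b=\lim b_m$ with $b_m$ regular, then $b+h:=\lim(b_m+h*\varphi_m)$ is an enhanced drift, and
\begin{equation}\label{pertest}
\nn{b+h}_{2\Lambda}\lesssim1,\qquad\bd_{2\Lambda}(b+h,b'+h')\lesssim\bd_\Lambda(b,b')+\|h-h'\|_{L^\infty_T\bC^{-\gamma_1}_a}.
\end{equation}
\end{lemma}
\begin{proof}
Since $h*\varphi_m\to h$ in $L^\infty_T\bC^{-\gamma_2}_a$ for $\gamma_2\in(\gamma_1,\gamma)$, it suffices to prove \eqref{pertest} for regular drifts. For $0<\lambda\le\sqrt T$ and $F\in L^1$,
\begin{equation}\label{dual}
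\Big|\int h_r\cdot F\Big|\lesssim\|h_r\|_{\bC_a^{-\gamma_1}}\lambda^{-\gamma_1}\Big(\|F\|_{L^1}+\sup_{|y|_a\le\lambda}(\lambda/|y|_a)^\gamma\|\delta_yF\|_{L^1}\Big).
\end{equation}
Indeed, the $j$th block of $F$ has $L^1$ norm at most $C(1\wedge(2^j\lambda)^{-\gamma})$ times the bracket, and we sum against $2^{j\gamma_1}$.

Expanding $S_n^{b+h}$ up to the first occurrence of $h$ gives
\[
S^{b+h}_n(s,t)=S^b_n(s,t)+\sum_{k+l=n-1}\int_s^tS^b_k(s,r)\,h_r\cdot\nabla_vS^{b+h}_l(r,t)\,\dif r .
\]
Fix $\Lambda=\Lambda_0<\dots<\Lambda_N=2\Lambda$. We show by induction that $\|S_n^{b+h}(s,t)\|_{\tau,\vartheta^{n\sigma}g_\tau^{\Lambda_n}}\lesssim1$. Apply \eqref{dual} with $\lambda^2=(r-s)\wedge(t-r)$ to
\[
F(w)=D_zS^b_k(s,r)(z,w)\;D'_{z'}\nabla_vS^{b+h}_l(r,t)(w,z').
\]
The kernel norms control the increments in $w$ of both factors. By \eqref{G} and the semigroup property of $g^{\Lambda_n}$, the bracket in \eqref{dual} is at most
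\[
C(r-s)^{-|D|/2}(t-r)^{-(1+|D'|)/2}\,D^+D'^+\big(\vartheta^{(n-1)\sigma}g_\tau^{\Lambda_n}\big).
\]
We multiply by $\lambda^{-\gamma_1}$ and integrate in $r$. The integral converges because $1+\gamma+\gamma_1<2$. It produces the factor $\tau^{(1-\gamma_1)/2-(|D|+|D'|)/2}$, and $(1-\gamma_1)/2\ge\sigma$. This closes the induction. Differences are estimated in the same way, changing one factor at a time.
\end{proof}

\section{Linear kinetic equations with enhanced drifts}\label{sec:lin}

Let $b$ be an enhanced drift. We work with the backward problem
\begin{equation}\label{back}
\partial_su+\Delta_vu+v\cdot\nabla_xu+b\cdot\nabla_vu+f=0,\qquad u(T)=u_T .
\end{equation}
For a time independent drift, \eqref{PDE} is by definition this problem with time reversed. Write $\Sigma_{s,t}=\sum_{n=0}^NS^b_n(s,t)$.

\begin{definition}\label{def:sol}
A Borel function $u$ of polynomial growth, uniformly in time, solves \eqref{back} if $u(T)=u_T$ and, for some $C$ and $q'$ and all $s<t$,
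\[
\Big\|u(s)-\Sigma_{s,t}u(t)-\int_s^t\Sigma_{s,r}f(r)\,\dif r\Big\|_{L^\infty_{q'}}\le C(t-s)^2 .
\]
\end{definition}

\begin{theorem}\label{cauchy}
For $u_T\in L^\infty_q$ and $f\in L^\infty_TL^\infty_q$, the unique solution of \eqref{back} is
\begin{equation}\label{rep}
u(s)=P^b_{s,T}u_T+\int_s^TP^b_{s,r}f(r)\,\dif r .
\end{equation}
As an element of $L^\infty_TL^\infty_{q+\kappa}$, it is a locally Lipschitz function of $b$. If $u_T\in\bC^1_q$, then
\[
\sup_s\|u(s)-P_{T-s}u_T\|_{\bC^{2-\alpha}_{q+\kappa}}\lesssim\|u_T\|_{\bC^1_q}+\|f\|_{L^\infty_TL^\infty_q}.
\]
\end{theorem}
\begin{proof}
We have $|(P^b_{s,t}-\Sigma_{s,t})F(z)|\lesssim\vartheta^{(N+1)\sigma}\br z^q\|F\|_{L^\infty_q}$. For $\vartheta\le1$ this is \eqref{K1}. For $\vartheta>1$ it follows from \eqref{P1} and Definition \ref{def:enh}. Since $N\sigma\ge3$, we may replace $\Sigma$ by $P^b$ in Definition \ref{def:sol}, at the cost of changing $C$ and $q'$. So \eqref{rep} is a solution.

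The difference $w$ of two solutions satisfies $\|w(s)-P^b_{s,t}w(t)\|_{L^\infty_{q'}}\lesssim\tau^2$ and $w(T)=0$. Telescoping over $n$ equal subintervals and using \eqref{P1} gives $\|w(s)\|_{L^\infty_{q'}}\lesssim1/n$. Hence $w=0$. The remaining assertions follow from \eqref{P2}--\eqref{P4}.
\end{proof}

The martingale problem is defined through \eqref{back}, as in \cite{DD,CC,HZZZ}. Let $z_t=(x_t,v_t)$ be the canonical process on $C([0,T];\R^{2d})$, with filtration $\mathcal F_t$.

\begin{definition}\label{def:mp}
A law $\mP$ solves the martingale problem for $b$ if $u(t,z_t)+\int_0^tf(r,z_r)\dif r$ is a $\mP$-martingale whenever $u$ solves \eqref{back} with bounded Borel $u_T$ and $f$.
\end{definition}

\begin{theorem}\label{mp}
For every initial law $\nu$ there is a unique solution $\mP^b_\nu$. It is Markov with transition density $P^b$, and $b\mapsto\mP^b_\nu$ is weakly continuous.
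\end{theorem}
\begin{proof}
Let $Z$ be a Markov process with transition density $P^b$, and condition on $Z_s=y$. If $\tau\br y^\kappa\le1$ we use \eqref{incr}, which holds for enhanced drifts by \eqref{K1}. Otherwise we use \eqref{P1}. In both cases the fourth moment of $Z_t-Z_s$ is at most $C\tau^2\br y^{4+2\kappa}$. Hence $\E|Z_t-Z_s|^4\lesssim\tau^2\br z^5$ if $Z_0=z$.

Kolmogorov's criterion gives a continuous version, and tightness on bounded sets of enhanced drifts. The finite dimensional laws are continuous in $b$ by \eqref{K2}. This proves weak continuity for $\nu=\delta_z$, and integration in $z$ gives the general case. By \eqref{rep}, $\mP^b_\nu$ solves the martingale problem.

Conversely, let $\mP$ be a solution. Take $u_T=0$ and $f(r,z)=\mathbf 1_{[t,t+\varepsilon]}(r)F(z)/\varepsilon$, with $F$ bounded and continuous. Letting $\varepsilon\to0$ gives $\E[F(z_t)|\mathcal F_s]=P^b_{s,t}F(z_s)$ for $s<t<T$. This determines $\mP$.
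\end{proof}

\section{Singular mean field equations}\label{sec:mv}

Let $b=\lim b_m$ be an enhanced drift with $b_m$ regular, and let $K\in\bC^{-\gamma_1/3}(\R^d)$ with $0<\gamma_1<\gamma$. For a finite signed measure $\rho$ on $\R^d$, regard $K*\rho$ as a distribution in $(x,v)$. Then
\begin{equation}\label{conv}
\|K*\rho\|_{\bC^{-\gamma_1}_a}\lesssim\|K\|_{\bC^{-\gamma_1/3}}\|\rho\|_{TV}.
\end{equation}
Following \cite[Definition 6.1]{HZZZ}, we say that $\mQ$ solves the martingale problem for \eqref{MV} if it solves the one for $b+K*\rho$, where $\rho_t=\mQ\circ x_t^{-1}$. This drift is enhanced by Lemma \ref{pert}.

\begin{theorem}\label{mv}
If $\int\br z^\kappa\nu(\dif z)<\infty$, then both conclusions of Theorem \ref{mainMV} hold with $b,b_m$ in place of $W,W_m$.
\end{theorem}
\begin{proof}
(i) For a measurable flow $\rho=(\rho_t)_{t\le T}$ of probability measures, let $\Phi(\rho)_t$ be the law of $x_t$ under $\mP^{b+K*\rho}_\nu$. By Theorem \ref{mp}, solutions correspond to fixed points of $\Phi$. The drifts $b+K*\rho$ form a bounded set. So \eqref{P1} bounds the $\kappa$th moments of all these processes, uniformly in time and in $\rho$.

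Divide $[0,T]$ into intervals $I_0,I_1,\dots$ of length $\varepsilon$. The transition operators on $I_i$ depend only on the drift on $I_i$. Changing the drift on one interval at a time, and using \eqref{P2} with $q=0$, \eqref{pertest} and \eqref{conv}, we get
\[
\sup_{t\in I_j}\|\Phi(\rho)_t-\Phi(\rho')_t\|_{TV}\le C\varepsilon^\sigma\sum_{i\le j}\sup_{t\in I_i}\|\rho_t-\rho'_t\|_{TV}.
\]
Choose $\varepsilon$ with $C\varepsilon^\sigma\le1/4$. Then $\Phi$ is a $\frac12$-contraction for the complete metric $\max_j2^{-j}\sup_{I_j}\|\rho_t-\rho'_t\|_{TV}$.

The same holds, with the same $\varepsilon$, for the maps $\Phi_m$ built from $(b_m,K_m)$. Since $K_m\to K$ in $\bC^{-\gamma_2/3}$ for $\gamma_2\in(\gamma_1,\gamma)$, the same estimates show that $\Phi_m\to\Phi$ uniformly. Hence the fixed points $\rho^m$ converge to $\rho$, and $b_m+K_m*\rho^m\to b+K*\rho$ as enhanced drifts. Theorem \ref{mp} gives weak convergence $\mQ_m\to\mQ$ of the laws. Estimate \eqref{P2} gives convergence of the densities in $L^1$.

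(ii) The Dyson terms of the drift $(b_m(z^1),\dots,b_m(z^M))$ on $\R^{2dM}$ are
\[
\sum_{n_1+\dots+n_M=n}S^{b_m}_{n_1}\otimes\dots\otimes S^{b_m}_{n_M}.
\]
By the Leibniz rule and \eqref{G}, these drifts form a Cauchy sequence for $\bd_{2\Lambda}$. The interaction term in \eqref{IPS} is bounded, and its version with $K_m$ converges to it in $\bC_a^{-\gamma_1}$. By Lemma \ref{pert} and Theorem \ref{mp}, \eqref{IPS} has a unique martingale solution $\mP^M$. It is the weak limit of the laws $\mP^M_m$ with coefficients $(b_m,K_m)$.

Let $H_t$ be the entropy of $\mP^M_m$ relative to $\mQ_m^{\otimes M}$ on $\mathcal F_t$. By Girsanov's theorem,
\[
H_t=\frac14\int_0^t\E^{\mP^M_m}\sum_i|\Delta_i(s)|^2\dif s,\qquad\Delta_i(s)=\frac1M\sum_{j\ne i}K_m(x^i_s-x^j_s)-K_m*\rho^m_s(x^i_s).
\]
Under $\mQ_m^{\otimes M}$, Hoeffding's inequality conditionally on $x^i_s$ gives $\E\exp(cM|\Delta_i|^2)\le2$, with $c=c(d,\|K\|_\infty)>0$. By convexity, $\E\exp(c\sum_i|\Delta_i|^2)\le2$. The entropy inequality then gives $c\,\E^{\mP^M_m}\sum_i|\Delta_i(s)|^2\le H_s+\log2$. So $H_T\le C$ by Gronwall's lemma, and lower semicontinuity yields $H(\mP^M|\mQ^{\otimes M})\le C$. Finally, exchangeability and superadditivity give $\lfloor M/k\rfloor H(\mP^{M,k}|\mQ^{\otimes k})\le C$.
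\end{proof}

\section{Gaussian fields are enhanced drifts}\label{sec:prob}

\subsection{Statement of the result}
Assume \eqref{S} and \eqref{A} with $0\le\beta<\alpha$. Fix $\gamma'>\gamma$ and $\theta>0$ with
\begin{equation}\label{par}
\gamma'+2\theta<1-\beta .
\end{equation}
Let $\phi=(\phi_1,\dots,\phi_d)$ be real Schwartz functions, even in $v$, and write $\hat\phi_i(\zeta)=\int\e^{-\ii\zeta\cdot z}\phi_i(z)\dif z$. Put
\[
W^\phi=(W_i*\phi_i)_{i\le d},\qquad|\phi|_\theta=\max_i\sup_\zeta(1+|\zeta|_a)^{-\theta}|\hat\phi_i(\zeta)| .
\]
The field $W^\phi$ is smooth, stationary and Gaussian, so it is almost surely regular.

\begin{theorem}\label{stoch}
There is $\Lambda$ such that, for every $p<\infty$ and all $\phi,\phi'$ with $|\hat\phi_i|,|\hat\phi_i'|\le2$,
\[
\big\|\bd_\Lambda(W^\phi,W^{\phi'})\big\|_{L^p(\Omega)}\le C_p\,|\phi-\phi'|_\theta .
\]
\end{theorem}

\begin{corollary}\label{cor}
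Almost surely, $W_m$ converges to an enhanced drift, which we again call $W$. It does not depend on $\varphi$.
\end{corollary}
\begin{proof}
The choice $\phi'=0$ shows that $\nn{W_m}<\infty$ almost surely. We have $|\hat\varphi_m(\zeta)-1|\lesssim m^{-\theta/3}(1+|\zeta|_a)^\theta$. So $W_{2^j}$ is almost surely Cauchy, and its limit satisfies $\|\bd(W_m,W)\|_{L^p}\lesssim m^{-\theta/3}$ for every mollifier. Take $p>3/\theta$ and apply the Borel--Cantelli lemma.
\end{proof}

\subsection{The diagram bound}
Let $b^1,\dots,b^n$ be fields of the form $W^\phi$. We require $|\hat\phi_i|\le2$ for all but one of them, and $|\phi|_\theta\le1$ for the remaining one. Let $k$ be the kernel of
\[
\int_{s_0+\dots+s_n=1}P_{s_n}\,b^n\cdot\nabla_vP_{s_{n-1}}\cdots b^1\cdot\nabla_vP_{s_0}\,\dif s .
\]
Let $D,D'$ be finite real linear combinations of translations and their derivatives. Assume that their symbols, defined by $D\e^{\ii\zeta\cdot z}=\widehat D(\zeta)\e^{\ii\zeta\cdot z}$, satisfy for real $\zeta,\chi$
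\begin{equation}\label{symb}
|\widehat D(\zeta+\ii\chi)|\le\e^{C_0|\chi|}(1+|\zeta|_a)^{1+\gamma'},\qquad|\widehat{D'}(\zeta+\ii\chi)|\le\e^{C_0|\chi|}(1+|\zeta|_a)^{\gamma'}.
\end{equation}

\begin{lemma}\label{diag}
For every $n\ge1$ there is $C$, depending only on $n,d,\beta,\gamma',\theta,C_0$, such that
\[
\bE|D_zD'_{z'}k(z,z')|^2\le Cc_\mu^n\exp(-|z'-\Gamma_1z|^2/C).
\]
\end{lemma}

\begin{proof}
({\sc Step 1: Fourier representation.}) We use the identity
\[
P_s\e^{\ii\zeta\cdot z}=\exp\Big(-\int_0^s|\eta+r\xi|^2\dif r\Big)\e^{\ii\xi\cdot x+\ii(\eta+s\xi)\cdot v}.
\]
Each of the two factors in the square gives a \emph{chain}. A chain has $n$ \emph{vertices}, at the times in $[0,1]$ at which the noise acts. It has $n+1$ \emph{edges} $e$, which are the complementary time intervals $I_e$, of lengths $s_e$. Wick's formula pairs the $2n$ vertices into $n$ \emph{lines}. We fix one pairing, and one vector index at each vertex.

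Each line $\ell$ carries a frequency $\zeta_\ell=(\xi_\ell,\eta_\ell)$. Each chain carries a path $\zeta(r)=(\xi(r),\eta(r))$, which starts from a free variable $\zeta(0)\in\R^{2d}$. On $I_e$, the component $\xi$ has a constant value $\xi_e$, and $\dot\eta=\xi_e$. The path jumps by $\zeta_\ell$ at one endpoint of $\ell$ and by $-\zeta_\ell$ at the other.

Let $\mathfrak m$ be the product of the measures $\mu(\dif\zeta_\ell)$ and of Lebesgue measure in the times and in the two initial frequencies. The contribution to the second moment is
\begin{equation}\label{feyn}
\int\mathcal C\prod_{\rm chains}\Big(\widehat D(\zeta(1))\,\widehat{D'}(-\zeta(0))\,\e^{\ii\zeta(1)\cdot z-\ii\zeta(0)\cdot z'}\Big)\prod_eA_e(\eta)\,\dif\mathfrak m .
\end{equation}
Here $\mathcal C$ is a constant times a product of entries of $Q(\zeta_\ell)$ and $\hat\phi(\pm\zeta_\ell)$. It is even in each $\eta_\ell$. For a $\mathbb C^d$-valued function $u$ we have put
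\[
A_e(u)=u_{i_e}(r_e-)\exp\Big(-\int_{I_e}u\cdot u\,\dif r\Big),
\]
where $r_e$ is the right end of $I_e$ and $i_e$ is the index at that vertex. The factor $u_{i_e}$ is absent on the last edge of a chain. The integral converges absolutely, because the $\hat\phi$ decay rapidly and each chain has an edge with $s_e\ge1/(n+1)$.

By Cauchy's theorem we may shift both initial frequencies by $\ii\chi$, where $\chi=(\chi_x,\chi_v)\in\R^{2d}$. From now on $\zeta(r)$ denotes the real path. The shift replaces $A_e(\eta)$ by $A_e(\eta+w_0)$, with $w_0(r)=\ii(\chi_v+r\chi_x)$. It also gives the product of the two phases the modulus $\e^{2\chi\cdot(z'-\Gamma_1z)}$.

\smallskip
({\sc Step 2: sectors and clusters.}) We split \eqref{feyn} into \emph{sectors} $\lambda_e^2/4<s_e\le\lambda_e^2$, with $\lambda_e\in\{1,\frac12,\frac14,\dots\}$, and fix one sector. Put $E_e=\int_{I_e}|\eta|^2\dif r$ and $E=\sum_eE_e$. Since $\eta$ is affine on $I_e$,
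\begin{equation}\label{loc}
\lambda_e\sup_{I_e}|\eta|+\lambda_e^3|\xi_e|\lesssim\sqrt{E_e}.
\end{equation}
In each chain choose an edge with the largest $\lambda_e$ and call it \emph{long}; it has $\lambda_e\gtrsim1$. The lengths of the other $2n$ edges are our time coordinates. We list these edges as $e_1,\dots,e_{2n}$, with scales $\lambda_1\le\dots\le\lambda_{2n}$, and set $\lambda_{2n+1}=1$.

Identify the four ends of the chains with a single extra vertex, the \emph{root}. Then $e_1,\dots,e_{2n}$ form a spanning tree. The \emph{clusters of level $j$} are the components of the graph with edges $e_1,\dots,e_j$. Any two clusters are nested or disjoint. A cluster without the root is a run of consecutive vertices in one chain. We call it \emph{closed} if its vertices are paired among themselves. The letters $J,J'$ always denote closed clusters, of any level, and $e\subset J$ means that both ends of $e$ lie in $J$.

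Suppose that $J$ is created by $e_j$ and is merged into a larger cluster by $e_{j'}$. Put $\lambda_J=\lambda_j$ and $R_J=1/\lambda_{j'}$. Then
\begin{equation}\label{nest}
R_J\ge1,\qquad\lambda_JR_J\le1,\qquad R_J\lambda_{J'}\ge1\quad\text{if }J\subsetneq J'.
\end{equation}
The edges $e\subset J$ have $\lambda_e\le\lambda_J$, and the two edges adjacent to $J$ have $\lambda_e\ge1/R_J$. Define
\[
\fg_J=1\wedge\lambda_J\Big(R_J+\max_{e\subset J}s_e|\xi_e|\Big).
\]

\smallskip
({\sc Step 3: symmetrization.}) Let $I_J$ be the time interval between the first and last vertices of $J$. Let $\eta_J$ be the value of $\eta$ just before $I_J$. On $I_J$ we write
\[
\eta=y_J+h_J,\qquad y_J(r)=\eta_J+\int_{\inf I_J}^r\xi(u)\,\dif u,
\]
so that $h_J$ is the sum of the jumps made so far within $J$.

Let $\epsilon_J$ change the sign of $\eta_\ell$ for all lines $\ell$ in $J$. It replaces $h_J$ by $-h_J$. It changes neither $\xi(\cdot)$ nor, outside $I_J$, the path $\eta(\cdot)$, because the jumps in $J$ add up to zero. By \eqref{S}, it preserves $\mathfrak m$ and all factors in \eqref{feyn} except the $A_e$. These maps commute. We may therefore average $\prod_eA_e$ over the group $\mG$ that they generate.

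Let $\mG_J$ be the subgroup generated by the $\epsilon_{J'}$ with $J'\subseteq J$. For a continuous $w:I_J\to\mathbb C^d$, with supremum norm $\|w\|$, let $F_J(w)$ be the average over $\mG_J$ of $\prod_{e\subset J}A_e(\eta+w)$. The function $y_J$ is invariant under $\mG_J$. There is an odd number of edges $e\subset J$, and each $A_e$ with $e\subset J$ is an odd functional. Hence
\begin{equation}\label{zero}
F_J(-y_J)=0 .
\end{equation}
Put $E_J=\sum_{e\subset J}E_e$ and
\[
\Pi_J=\prod_{e\subset J}\lambda_e^{-1}\prod_{J'\subsetneq J}\fg_{J'}\sum_{\epsilon\in\mG_J}\e^{-cE_J\circ\epsilon}.
\]
We claim that, for all $w$,
\begin{equation}\label{claim}
|F_J(w)|\lesssim\e^{C\|w\|^2/R_J^2}\big(1+|\eta_J|/R_J\big)^C\,\fg_J\,\Pi_J .
\end{equation}

We argue by induction on the size of $J$, allowing $C$ and $c$ to change at each stage. The groups of the maximal $J'\subsetneq J$ act on disjoint sets of lines, and each affects only the factors $A_e$ with $e\subset J'$. Averaging over them first replaces these factors by $F_{J'}(w)$. For each remaining edge we use \eqref{loc} and $\mathrm{Re}\,(\eta+w)\cdot(\eta+w)\ge\frac12|\eta|^2-3|w|^2$ to get
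\[
|A_e(\eta+w)|\lesssim\lambda_e^{-1}\e^{C\lambda_e^2\|w\|^2}\e^{-E_e/4}.
\]
Now apply \eqref{claim} to each $J'$, recalling that $1/R_{J'}\le\lambda_J$. If $J'$ starts at the same vertex as $J$, then $|\eta_{J'}|/R_{J'}\le\lambda_J|\eta_J|$. Otherwise the edge $e$ preceding $J'$ is one of the remaining edges. Then $|\eta_{J'}|/R_{J'}\lesssim\sqrt{E_e}$, and powers of this quantity are absorbed by $\e^{-E_e/8}$. This proves, for all $w$,
\begin{equation}\label{nogain}
|F_J(w)|\lesssim\e^{C\lambda_J^2\|w\|^2}\big(1+\lambda_J|\eta_J|\big)^C\,\Pi_J .
\end{equation}

Let $Y=\|y_J+w\|$. If $Y=0$, then $F_J(w)=0$. Suppose that $0<\lambda_JY<1$. The function
\[
\omega\mapsto F_J\big(-y_J+\omega(y_J+w)\big)
\]
is entire. It vanishes at $0$ by \eqref{zero} and equals $F_J(w)$ at $1$. On the disc $|\omega|\le1/(\lambda_JY)$, the argument of $F_J$ is within $2/\lambda_J$ of $w$. So the function obeys the bound \eqref{nogain} on this disc, with a larger $C$. By the Schwarz lemma, we may insert the factor $\lambda_JY$ on the right of \eqref{nogain}. In all cases we thus gain the factor
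\[
1\wedge\lambda_JY\lesssim\fg_J\big(1+(|\eta_J|+\|w\|)/R_J\big).
\]
Since $\lambda_J\le1/R_J$, this proves \eqref{claim}.

The argument for \eqref{nogain} also applies to the whole diagram, with its maximal closed clusters and with $w=w_0$. It bounds the average of $\prod_eA_e(\eta+w_0)$ over $\mG$ by
\[
C\e^{C|\chi|^2}\prod_{e\text{ not last}}\lambda_e^{-1}\prod_J\fg_J\sum_{\epsilon\in\mG}\e^{-cE\circ\epsilon}.
\]
Using the invariance under $\mG$, we reduce to the term $\epsilon=\mathrm{id}$. Up to a power of $1+E$ and a factor $\e^{C|\chi|}$, \eqref{symb} and \eqref{loc} bound $\widehat D$ by $\lambda_e^{-1-\gamma'}$ for the last edge $e$ of its chain, and $\widehat{D'}$ by $\lambda_e^{-\gamma'}$ for the first. In the same sense $|\mathcal C|\lesssim\lambda_1^{-2\theta}$, since each $\pm\zeta_\ell$ is a jump of the path. Hence the sector contributes at most
\begin{equation}\label{sector}
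C\e^{2\chi\cdot(z'-\Gamma_1z)+C|\chi|^2}\prod_{j=1}^{2n}\lambda_j^{-1-\gamma'-2\theta}\int\e^{-cE}\prod_J\fg_J\,\dif\mathfrak m .
\end{equation}

\smallskip
({\sc Step 4: the volume estimate.}) Let $\mathcal G_j$ be the multigraph whose vertices are the clusters of level $j$ and whose edges are the lines. It is a contraction of $\mathcal G_{j-1}$. We can therefore choose maximal spanning forests $\mathcal T_j$ of $\mathcal G_j$ with
\[
\emptyset=\mathcal T_{2n}\subseteq\dots\subseteq\mathcal T_0=\{\text{all lines}\},
\]
where $\mathcal T_{j-1}\setminus\mathcal T_j$ has at most one element. If it has one, we call $j$ a \emph{loop index} and give that line the \emph{scale} $1/\lambda_j$. We shall prove that, within the sector and for $L\ge1$,
\begin{equation}\label{vol}
\int_{E\le L^2}\prod_J\fg_J\,\dif\mathfrak m\lesssim L^Cc_\mu^n\prod_{j=1}^{2n}\lambda_j^2\log(2/\lambda_j)\prod_{j\text{ loop}}\lambda_j^{-2\beta}\prod_J\lambda_JR_J .
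\end{equation}

For each edge $e$ which is not long, we fix $M_e\in\{1,2,4,\dots\}$ and restrict to $\lambda_e^2|\xi_e|\le M_e$. If $M_e>1$, we also restrict to $\lambda_e^2|\xi_e|>M_e/2$. By \eqref{loc} there are at most $C\log(2L/\lambda_e)$ possible values of $M_e$. Let $\Xi$ be the resulting subset of $\{E\le L^2\}$.

Let $e(J)$ be the edge $e\subset J$ with the largest $M_e$, ties being broken by a fixed order. Call $e$ \emph{special} if $e=e(J)$ and $M_e>R_J$ for some $J$. Let $J(e)$ be the largest such $J$, and give the variable $s_e$ the \emph{scale} $R_{J(e)}$. If $e'\ne e$ are special and $e'\subset J(e)$, then
\begin{equation}\label{tri}
J(e')\subsetneq J(e).
\end{equation}
Otherwise $J(e)\subseteq J(e')$, and $e'$ would be the maximal edge of $J(e)$ as well.

The key point is the following rigidity property. \emph{Let $R\ge1$. Suppose that two points of $\Xi$ differ only in the initial frequencies and in line frequencies and special times of scale at most $R$. Write $\delta$ for the difference of values at the two points. Then}
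\begin{equation}\label{rigid}
|\delta\zeta_\ell|_a\lesssim LR\ \text{ for all lines }\ell,\qquad|\delta s_e|\,|\xi_e|\lesssim LR\ \text{ for all special }e .
\end{equation}

To prove this, let $j$ be the number of indices $i\le2n$ with $\lambda_i<1/R$. The lines of scale at most $R$ are those of $\mathcal T_j$. The edges adjacent to a non-root cluster of level $j$ have $\lambda_e\gtrsim1/R$. By \eqref{loc}, the jumps of $\xi$ in such a cluster add up to $O(LR^3)$, at both points. Only lines of the forest $\mathcal T_j$ contribute to the difference of these sums. Removing non-root leaves of the forest one at a time gives $\delta\xi_\ell=O(LR^3)$ for all $\ell$. Since $\xi=O(L)$ on the long edges, also $\delta\xi_e=O(LR^3)$ for all $e$.

Next we show that $\delta(s_e\xi_e)=O(LR)$ for every edge. If $\lambda_e\gtrsim1/R$, then $\lambda_e^2|\xi_e|=O(LR)$ at both points, by \eqref{loc}. This covers the long edges. If $\lambda_e<1/R$, then
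\begin{equation}\label{lin}
\delta(s_e\xi_e)=(\delta s_e)\,\xi_e+O(LR),
\end{equation}
which settles the edges with $\delta s_e=0$. There remain the special edges of scale at most $R$. For such an edge $e$, the jumps in $J(e)$ cancel. So $\sum_{e'\subset J(e)}s_{e'}\xi_{e'}$ is the change of $\eta$ across $J(e)$. By \eqref{loc} on the two adjacent edges, it is $O(LR_{J(e)})=O(LR)$ at both points. In view of \eqref{tri}, induction on the size of $J(e)$ gives $\delta(s_e\xi_e)=O(LR)$. The second bound in \eqref{rigid} follows from \eqref{lin} if $\lambda_e<1/R$, and from $|\delta s_e|\le\lambda_e^2$ otherwise.

Finally, consider a non-root cluster of level $j$. The sum of the jumps of $\eta$ in it equals the change of $\eta$ across it, which is $O(LR)$, minus $\sum s_e\xi_e$ over its edges. The difference of these sums at the two points is therefore $O(LR)$. Removing leaves again gives $\delta\eta_\ell=O(LR)$. This proves \eqref{rigid}.

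We now estimate $\mathfrak m(\Xi)$ by integrating one variable at a time. After each integration we pass to the projection of $\Xi$ onto the remaining variables. These projections are $\sigma$-compact, hence measurable. We start with the initial frequencies. They are related to the frequencies at the start of the long edges by affine maps of determinant one, so they contribute at most $CL^C$. Then we integrate the line frequencies and special times, in the order of increasing scale. By \eqref{rigid} and \eqref{A}, a line of scale $R$ contributes at most $Cc_\mu(LR)^{2\beta}$. A special time contributes at most $CL\lambda_e^2R_{J(e)}/M_e$, because $M_e>1$. Each of the other times contributes at most $\lambda_e^2$. Thus
\begin{equation}\label{volXi}
\mathfrak m(\Xi)\lesssim L^Cc_\mu^n\prod_{j=1}^{2n}\lambda_j^2\prod_{j\text{ loop}}\lambda_j^{-2\beta}\prod_{e\text{ special}}\frac{R_{J(e)}}{M_e}.
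\end{equation}

If $M_{e(J)}\le R_J$, then $\fg_J\le2\lambda_JR_J$ on $\Xi$. We group the other closed clusters according to the special edge $e=e(J)$. Each group has the form $J_1\subsetneq\dots\subsetneq J_r=J(e)$. We use $\fg_{J_1}\le2\lambda_{J_1}M_e$, and $\fg_{J_i}\le1$ for $i>1$. By \eqref{nest},
\[
\frac{R_{J(e)}}{M_e}\prod_{i=1}^r\fg_{J_i}\le2\lambda_{J_1}R_{J_r}\le2\prod_{i=1}^r\lambda_{J_i}R_{J_i}.
\]
Combining this with \eqref{volXi} and summing over the $M_e$ proves \eqref{vol}.

\smallskip
({\sc Step 5: power counting.}) Let $l_j$ be the number of loop indices not exceeding $j$, and let $c_j$ be the number of closed clusters of level $j$. Then
\begin{equation}\label{abel}
\prod_{j=1}^{2n}\lambda_j\prod_{j\text{ loop}}\lambda_j^{-2\beta}\prod_J\lambda_JR_J=\prod_{j=1}^{2n}\Big(\frac{\lambda_j}{\lambda_{j+1}}\Big)^{j+c_j-2\beta l_j}.
\end{equation}
Let $k_j$ be the number of components of $\mathcal G_j$ that do not contain the root. There are $2n-j$ non-root clusters of level $j$. Hence $|\mathcal T_j|=2n-j-k_j$ and $l_j=n-|\mathcal T_j|=j-n+k_j$. Each of these $k_j$ components contains at least two clusters, unless it is a single closed cluster. So $2n-j\ge2k_j-c_j$, that is, $2l_j\le j+c_j$. The exponent in \eqref{abel} is therefore at least $(1-\beta)j$, and \eqref{abel} is at most $\prod_j\lambda_j^{1-\beta}$.

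Insert \eqref{vol} into \eqref{sector}, using $\e^{-cE}\le\sum_{L\in\mathbb N}\e^{-c(L-1)^2}\mathbf 1_{E\le L^2}$. The sector contributes at most
\[
Cc_\mu^n\,\e^{2\chi\cdot(z'-\Gamma_1z)+C|\chi|^2}\prod_{j=1}^{2n}\lambda_j^{1-\beta-\gamma'-2\theta}\log(2/\lambda_j).
\]
By \eqref{par}, this is summable over the sectors. It remains to choose $\chi=-(z'-\Gamma_1z)/C$.
\end{proof}

\subsection{Proof of Theorem \ref{stoch}}
The drifts do not depend on time, so we write $S_n(t)=S_n(0,t)$. Fix $n\le N$.

\smallskip
({\sc Step 1: dyadic times.}) Let $t\le T$ be a power of two, and put $\Theta_tz=(t^{3/2}x,t^{1/2}v)$. Then
\[
t^{2d}S^b_n(t)(\Theta_tz,\Theta_tz')=S_n^{\sqrt t\,b\circ\Theta_t}(1)(z,z').
\]
The field $\sqrt t\,W\circ\Theta_t$ satisfies \eqref{S}, and it satisfies \eqref{A} with constant $Cc_\mu t^{1-\beta}$. The rescaling multiplies $|\phi-\phi'|_\theta$ by at most $Ct^{-\theta/2}$. Let $k_t$ be the rescaled difference of the $n$th Dyson terms of $W^\phi$ and $W^{\phi'}$. By multilinearity, it is a sum of $n$ multiples of kernels of the type in Lemma \ref{diag}. It lies in the sum of the first $n+1$ Wiener chaoses, where all moments are comparable. Since $n(1-\beta)/2-\theta/2\ge n\sigma+\theta/2$, we obtain, for $D,D'$ satisfying \eqref{symb},
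\begin{equation}\label{mom}
\|D_zD'_{z'}k_t(z,z')\|_{L^p(\Omega)}\le C_p\,|\phi-\phi'|_\theta\,t^{n\sigma+\theta/2}\,\e^{-c|z'-\Gamma_1z|^2},
\end{equation}
with $c>0$ independent of $p$.

For bounded $y$ we have
\[
|\e^{\ii(\zeta+\ii\chi)\cdot y}-1|\lesssim\e^{C|\chi|}\big(|y|_a(1+|\zeta|_a)\big)^r
\]
for $r\in[0,1]$, and for $r\in[0,3]$ if $y=(x,0)$. So the operators in $\mathfrak D$ and $\mathfrak D'$ with $|y|_a\le1$ satisfy \eqref{symb} up to a constant. Set them equal to zero when their increment is zero, and compose them with bounded translations. Because $\gamma'>\gamma$, the same inequality shows that they depend H\"older continuously on the increment and on the translation, in the norms defined by \eqref{symb}.

Kolmogorov's criterion for large $p$ now shows that \eqref{mom} survives a supremum inside the norm. The supremum runs over $D\in\mathfrak D$ and $D'\in\mathfrak D'$ with $|y|_a\le1$, and over $z\in U$, $z'\in U'$, where $U,U'$ are cubes of the integer lattice with centers $z_U,z_{U'}$. The last factor in \eqref{mom} becomes $\e^{-c|z_{U'}-\Gamma_1z_U|^2}$, with a smaller $c$. Divide this supremum by
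\[
t^{n\sigma}\br{\Theta_tz_U}^{n\kappa\sigma}\,\e^{-c|z_{U'}-\Gamma_1z_U|^2/2}
\]
and sum the $p$th moments over $U'$, $U$ and $t$. For large $p$ we have $\sum_U\br{\Theta_tz_U}^{-p\kappa\sigma}\lesssim t^{-2d}$ and $\sum_tt^{p\theta/2-2d}<\infty$. Undoing the scaling gives the bound of Theorem \ref{stoch} for some $\Lambda$, with the supremum in $\bd_\Lambda$ restricted to times $\tau$ that are powers of two.

\smallskip
({\sc Step 2: all times.}) By continuity it suffices to treat a dyadic rational $t$. Write $t=h_0+h_1+\dots+h_r+h_{r+1}$. Here $h_0=h_{r+1}\in(t/4,t/2]$ is a power of two, and $h_1,\dots,h_r$ are distinct powers of two. By \eqref{chen},
\[
S_n(t)=\sum_{n_0+\dots+n_{r+1}=n}S_{n_0}(h_0)\cdots S_{n_{r+1}}(h_{r+1}).
\]
After merging consecutive inner factors with $n_i=0$, each product has at most $2n+3$ factors. We apply \eqref{prod} and \eqref{G}, with $2\Lambda$ in the final majorant, and we use
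\[
\sum_{n_0+\dots+n_{r+1}=n}\ \prod_ih_i^{n_i\sigma}\le\Big(\sum_ih_i^\sigma\Big)^n\lesssim t^{n\sigma}.
\]
Changing one factor at a time, we bound $\bd_{2\Lambda}(W^\phi,W^{\phi'})$ by the restricted distance of Step 1 times a polynomial in the restricted distances of $W^\phi$ and $W^{\phi'}$ from $0$. H\"older's inequality completes the proof.\qed

\subsection{Proofs of Theorems \ref{main} and \ref{mainMV}}
Corollary \ref{cor} and Theorem \ref{ext} give Theorem \ref{main}(i). Theorem \ref{cauchy} gives part (ii), with convergence in $L^\infty_TL^\infty_{q+\kappa}$. Applied with some $\alpha'\in(\beta\vee\frac12,\alpha)$, it also bounds $u_m-u$ in $L^\infty_T\bC^{2-\alpha'}_{q+\kappa}$. Interpolation then gives the stated convergence. Theorem \ref{mp} gives part (iii), apart from \eqref{weak}. Theorem \ref{mainMV} follows from Theorem \ref{mv}, applied with $\kappa=1/j$ for every $j\ge2$.

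To prove \eqref{weak}, add variables $(\bar x,\bar v)\in\R^{2d}$ and consider the $\R^{2d}$-valued field $(W(x,v),W(x,v))$. It satisfies \eqref{S} and \eqref{A}. Theorem \ref{stoch} allows different mollifiers in different components, so it applies to
\[
b_{m,k}=(W_m,\ W_k-W_m).
\]
As in Corollary \ref{cor}, almost surely there are enhanced drifts $b_{\infty,k}=\lim_mb_{m,k}$ and $b_\infty=\lim_mb_{m,m}$, and $b_{\infty,k}\to b_\infty$. Fix such a realization.

Let $Z^m$ solve \eqref{SDE} with drift $W_m$ and Brownian motion $B$. The laws of $(Z^m,B)$ are tight; let $(Z,B)$ be a limit point. Then $\dot X=V$, and $B$ is a Brownian motion in the joint filtration. Define the continuous functional
\[
R^k(Z,B)_t=\int_0^tW_k(Z_s)\,\dif s-(V_t-V_0-\sqrt2B_t).
\]
For the drift $b_{m,k}$, the extra velocity started at $0$ is $\sqrt2\bar B+R^k(Z^m,B)$, where $\bar B$ is an independent Brownian motion. For $b_{m,m}$ it is $\sqrt2\bar B$. Let $m\to\infty$ and then $k\to\infty$. By Theorem \ref{mp}, $\sqrt2\bar B+R^k(Z,B)$ converges in law to $\sqrt2\bar B$. Therefore $R^k(Z,B)$ is tight in $C([0,T];\R^d)$. By independence, its characteristic functional tends to $1$. Hence $R^k(Z,B)\to0$ in probability, which is \eqref{weak}.\qed

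\begin{remark}\label{rem:source}
Let $F$ be a scalar field such that $(W,F)$ is stationary, centered, Gaussian, and satisfies \eqref{S} and \eqref{A}. Regard $(W,F)$ as a drift in dimension $d+1$ which does not depend on $(x_{d+1},v_{d+1})$. For smooth fields, $u$ solves \eqref{PDE} with source $f+F$ exactly when $u+v_{d+1}$ solves the enlarged equation with source $f$. So Theorem \ref{main}(ii), with $q\ge1$, also covers sources as singular as the drift.
\end{remark}

\section{Sharpness of the assumptions}\label{sec:sharp}

We prove Theorem \ref{sharp}. The fields below depend only on some of the velocity variables. We write $\psi_m$ for the marginal of $\varphi_m$ in those variables, and $F_m=F*\psi_m$.

\begin{proof}[Proof of {\rm(i)}]
Let $F$ be white noise on $\R^2$, and put $W=(F(v_2,v_3),0,0)$. Then \eqref{S} and \eqref{A} hold with $\beta=1$. For the drift $W_m$, the first velocity at time $T$ is
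\[
\sqrt2B^1_T+\int_0^TF_m(\sqrt2B^2_s,\sqrt2B^3_s)\,\dif s .
\]
Given $B$, the integral is a centered Gaussian variable with variance $\|\Pi*\psi_m\|_{L^2}^2$, where $\Pi$ is the occupation measure of $\sqrt2(B^2,B^3)$. A planar Brownian path has zero area, so $\Pi$ is singular and the variance tends to infinity. Hence $\bE\,\mP^{W_m}_{\delta_0}(|v_T|\le R)\to0$ for every $R$. By Fatou's lemma, almost surely $\liminf_m\mP^{W_m}_{\delta_0}(|v_T|\le R)=0$ for all $R$.
\end{proof}

\begin{proof}[Proof of {\rm(ii)}]
Let $v'=(v_2,v_3,v_4)$ and $W=(F(v'),0,0,0)$, where $F$ has spectral density
\[
\sum_{j\ge1}j^{-2}2^{-j^4}\,\mathbf 1\{2^{j^4}\le|\eta|\le2^{j^4+1}\},\qquad\eta\in\R^3 .
\]
The $j$th term contributes at most $Cj^{-2}$ to \eqref{HA} with $\beta=1$. So \eqref{HA} and \eqref{S} hold. We have $u_m(1)=v_1+\int_0^1\e^{s\Delta}F_m\,\dif s$. Thus $G_m=\partial_{v_2}u_m(1)$ is a stationary Gaussian field in $v'$, with variance at most $C\sum j^{-2}$.

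Let $\mathcal K$ be the Fourier transform of $\eta_2^2|\eta|^{-4}\mathbf 1\{1\le|\eta|\le2\}$. It vanishes at infinity. If $j$ is large and $m$ is large in terms of $j$, the $j$th shell contributes to $G_m$ an independent field with covariance $j^{-2}\mathcal K(2^{j^4}v')$, up to a uniform error $o(j^{-2})$. So the unit ball contains $c2^{3j^4}$ points at which the values of $G_m$ are $c/j$ apart in $L^2(\Omega)$.

By Sudakov's inequality \cite{LT}, $n$ centered jointly Gaussian variables that are $\varepsilon$ apart in $L^2$ have expected maximum at least $c\varepsilon\sqrt{\log n}$. Hence $\liminf_m\bE\sup_{|v'|\le1}G_m\ge cj$ for every large $j$. The variance of the supremum of a Gaussian field is at most its largest pointwise variance. So \eqref{blow} follows.
\end{proof}

\begin{proof}[Proof of {\rm(iii)}]
Let $F$ be white noise on $\R$, let $U=(1-\partial^2)^{-1/2}F$, and put $W=(F(v_2),U'(v_2))$. The spectral density is bounded, so \eqref{A} holds with $\beta=1/2$. The cross spectral density is odd in $\eta$, so \eqref{S} fails. The process $U$ is continuous, so $U_m=U*\psi_m\to U$ locally uniformly.

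We have $u_m=v_1+w_m(t,v_2)$, where $\e^{U_m}\partial_tw_m=(\e^{U_m}w_m')'+\e^{U_m}F_m$ and $w_m(0)=0$. For a nonzero $0\le\phi\in C_c^\infty(-1,1)$ this gives
\begin{equation}\label{test}
\int\phi\,\e^{U_m}F_m=\int\phi\,\e^{U_m}w_m(1)+\int_0^1\!\!\int\phi'\,\e^{U_m}w_m' .
\end{equation}
By the product rule for the Skorokhod integral \cite[Section 1.3]{Nu}, the left side equals
\[
c_m\int\phi\,\e^{U_m}+\mathcal I_m,\qquad c_m=\bE[U_m(0)F_m(0)]=\frac1{2\pi}\int\frac{|\hat\psi_m(\eta)|^2}{(1+\eta^2)^{1/2}}\,\dif\eta .
\]
Here $\mathcal I_m$ is the Skorokhod integral of $(\phi\,\e^{U_m})*\psi_m$ with respect to $F$. Its second moment is at most the sum of the mean square $L^2$ norms of the integrand and of its Malliavin derivative. Both are bounded in $m$, because $U_m(0)$ has bounded variance. By Fatou's lemma, $c_m\to\infty$. So the left side of \eqref{test} tends to infinity in probability, and \eqref{blow} follows.
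\end{proof}

\end{document}
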